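# The Jancovici–Lebowitz–Manificat law and hole probabilities for Coulomb gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1993 Jancovici, Lebowitz and Manificat predicted the probability of a charge imbalance $Q$ in a ball of radius $R$ in the one-component plasma. We prove their prediction, with sharp constants, throughout the range $Q\gg R^{d-1}$, at every temperature and in every dimension $d\ge2$. We also find the hole probability of a general domain. For the planar gas with coupling $0<\Gamma\le2$ we prove the law in all of its regimes. The estimates are uniform in the number of particles.

## 1. Introduction

### 1.1 The problem

Let $d\ge2$ and $\beta>0$. Let $g$ be the Coulomb kernel with $-\Delta g=\delta_0$, so $g=-\frac1{2\pi}\log|x|$ for $d=2$ and $g=c_d|x|^{2-d}$ for $d\ge3$. Let $\mathbb P^W$ be the probability measure on $(\mathbb R^d)^N$ with density proportional to $e^{-\beta H}$, where
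$$H=\sum_{i<j}g(x_i-x_j)+\sum_iW(x_i).$$
The one-component plasma is $\mathbb P=\mathbb P^V$ with $V=|x|^2/(2d)$. Its particles fill the centred ball $\Sigma=B(0,R_N)$ of volume $N$. For $d=2$ put $\Gamma=\beta/2\pi$. The case $\Gamma=2$ is the Ginibre ensemble.

Write $X=\sum_i\delta_{x_i}$, $B_R=B(x_0,R)$ and $D_R=X(B_R)-|B_R|$. The JLM law, formulated in [JLM] for $d=2,3$, says that in the limit $N\to\infty$,
$$\mathbb P(|D_R|\ge R^\alpha)=e^{-R^{\varphi_d(\alpha)+o(1)}},\qquad 
\varphi_d(\alpha)=\begin{cases}2\alpha-(d-1),&\frac{d-1}2<\alpha\le d-1,\\ 3\alpha-2(d-1),&d-1\le\alpha\le d,\\ 2\alpha-(d-2),&\alpha\ge d.\end{cases}$$

### 1.2 Previous results

- For the Ginibre ensemble the law follows from exact formulas [JLM, Sh, FL]. Adhikari and Reddy [AR] found the hole probabilities of general domains for the infinite Ginibre ensemble.
- For $d=2$ and general $\beta$, sharp results are known for macroscopic sets, where $R\asymp\sqrt N$. See [Ad, Ch] for holes and [GN] for $4/3<\alpha<2$.
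- For general $\beta$ and $R$ independent of $N$, Thoma [Th] proved the upper bound for extreme overcrowding, $\alpha>d$. Armstrong and Serfaty [AS] proved local laws and discrepancy bounds. Leblé [Le] proved hyperuniformity in the plane and recorded the JLM law as open for $\Gamma\neq2$.
- The analogous law is known for the zeros of the Gaussian entire function [NSV] and for the hierarchical Coulomb gas [NY].

A recent preprint [BL] concerns the existence of a fluid phase of the planar gas. I have not had access to its text, and it may overlap with the planar results below, particularly Theorem 3(b).

### 1.3 New results

Fix $\theta\in(0,1)$. Constants may depend on $d,\beta,\theta$, and on $U$ or $A$ where these appear. They never depend on $N$, $R$ or $x_0$.

Given a real number $n\ge0$ with $n\ne|B_R|$, define $r$ by $|B_r|=n$, and set
$$Q=\big|n-|B_R|\big|,\qquad \lambda=\min\Big(R,\frac Q{R^{d-1}}\Big),\qquad I(R,n)=\frac12\left|\int_r^R\frac{(|B_s|-n)^2}{|\partial B_s|}\,ds\right|.$$

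**Theorem 1.** Let $d\ge2$ and $\beta>0$. Let $\mathcal A$ be the event $\{X(B_R)\le n\}$ if $n<|B_R|$, and $\{X(B_R)\ge n\}$ if $n>|B_R|$. Then
$$\log\mathbb P(\mathcal A)=-(1+o(1))\,\beta I(R,n)\qquad\text{as }\lambda\to\infty,$$
uniformly over all $N,x_0,R,n$ with $B_{\max(r,R)}\subset\theta\Sigma$.

In particular, for either sign of the imbalance,
$$-\log\mathbb P(\mathcal A)\sim\frac{\beta Q^3}{6|\partial B_R|^2}\qquad\text{when }R^{d-1}\ll Q\ll R^d.$$
For $Q\gg R^d$ the rate is $\frac\Gamma4Q^2\log(Q/R^2)$ if $d=2$, and $\frac\beta2c_dQ^2R^{2-d}$ if $d\ge3$.

For a bounded open set $U$, let $\tau_U\in H^1_0(U)$ solve $-\Delta\tau_U=1$. The torsional rigidity of $U$ is $T(U)=\int\tau_U=\int|\nabla\tau_U|^2$.

**Theorem 2.** Let $d\ge2$, $\beta>0$, and let $U$ be a bounded open set with smooth boundary. If $R\ge R_0$ and $x_0+RU\subset\theta\Sigma$, then
$$\log\mathbb P\big(X(x_0+RU)=0\big)=-\frac\beta2T(U)R^{d+2}+O(R^d\Lambda_R),$$
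where $\Lambda_R=\log R$ for $d=2$ and $\Lambda_R=R^{(d-2)/(d-1)}$ for $d\ge3$. For Lipschitz $U$ the formula holds with error $o(R^{d+2})$.

For the Ginibre ensemble and a disc, the next term has order $R^2\log R$ [Fo]. So the planar error term cannot be improved in general.

**Theorem 3.** Fix $A\ge1$. Let $R\ge R_0$ and $R^{(d-1)/2}\le Q\le AR^{d-1}$.

(a) For all $d\ge2$ and $\beta>0$, if $B_R\subset\theta\Sigma$, then $\mathbb P(|D_R|\ge Q)\ge e^{-CQ^2/R^{d-1}}$.

(b) If $d=2$, $0<\Gamma\le2$, $x_0=0$ and $R\le c\sqrt N$, then $\mathbb P(|D_R|\ge Q)\le Ce^{-cQ^2/R}$.

**Corollary.** Let $x_0=0$ and fix $\alpha$. For large $R$ and all $N\ge N_0(R)$,
$$-\log\mathbb P(|D_R|\ge R^\alpha)\asymp R^{\varphi_d(\alpha)},$$
with an extra factor $\log R$ when $d=2$ and $\alpha>2$, in each of these cases:

1. $d\ge2$, $\beta>0$ and $\alpha>d-1$;
2. $d=2$, $0<\Gamma\le2$ and $\alpha>\frac12$, which is the entire JLM law.

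The Corollary is immediate from Theorems 1 and 3. By uniformity in $N$ and Lemma 4(b) below, these estimates pass to every infinite-volume limit point. We do **not** prove the upper bound for $\alpha\le d-1$ when $\Gamma>2$ or $d\ge3$.

### 1.4 Method

As in [AR], the cost of a hole is the energy of sweeping its charge to the boundary by balayage. There, discreteness is controlled through Fekete points, which cannot be moved to a place of lower potential. To reach scales independent of $N$, [AR] use the determinantal structure.

We use a positive-temperature estimate that resembles the Fekete property (Lemma 5). It shows that the electrostatic prediction is correct up to an error proportional to the *swept charge*, rather than to $N$. The use of subharmonicity in one particle goes back to Lieb and was developed in [Th]. Computing Laplace transforms by perturbing the potential is standard; see [Se].

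## 2. The electric potential

Put $\Sigma'=\frac{1+\theta}2\Sigma$. The hypotheses of the theorems force $N$ to be large, and we assume this throughout. All potentials $W$ satisfy $W-V\in C_c^\infty$. We write $\rho$ and $\rho_2$ for the one- and two-point correlation functions.

**Lemma 4** (Thoma [Th, Theorems 1 and 2]).

(a) Suppose $0<\eta\le1$ and $\Delta W\le A\eta^{-d}$. For all $z$, all $s\ge\eta$ and all $n\ge C(s/\eta)^d$,
$$\mathbb P^W\big(X(B(z,s))\ge n\big)\le\exp(-cn^2s^{2-d}).$$

(b) Under $\mathbb P$, we have $\rho\le C$ and $\rho_2\le C$.

Part (a) is stated in [Th] for $\eta=1$, with explicit dependence on $\beta$. The substitution $x=\eta y$ replaces $\beta$ by $\beta\eta^{2-d}\ge\beta$ and gives the form above. Summing the tail and then using Jensen's inequality gives, for each fixed $a\ge1$,
$$\mathbb E^We^{a\eta^{2-d}X(B(z,a\eta))}\le e^{C_a\eta^{2-d}},\qquad \mathbb E^WX(B(z,a\eta))\le C_a.\tag{1}$$

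Fix a smooth radial probability density $\kappa_1$ supported in the open unit ball. Put $\kappa_\eta=\eta^{-d}\kappa_1(\cdot/\eta)$ and $\tilde f=f*\kappa_\eta$. Define
$$h=W+g*X,\qquad h_i=h-g(\cdot-x_i),\qquad K(L)=\eta^{2-d}+\log\frac{2+L}\eta .$$

**Lemma 5.** Suppose $W-V\in C_c^\infty(\Sigma')$ and $m\le\Delta W\le A\eta^{-d}$, with $m,\eta\in(0,1]$. Put $K'=K(L)+\log(1/m)$. If $z,z'\in\Sigma'$, $|z-z'|\le L$ and $|y-z|\le L+1$, then
$$\mathbb E^We^{\frac\beta2(\tilde h(z)-h(y))}\le e^{CK'}\rho(y)^{1/2},\tag{2}$$
$$\mathbb E^We^{\frac\beta2|\tilde h(z)-\tilde h(z')|}\le e^{CK'}.\tag{3}$$

*Proof.* **Step 1: a barrier.** Let $B^*=B(z,\frac{1-\theta}2R_N)\subset\Sigma$, and set
$$\Psi=\big[V+g*1_\Sigma-(g*1_\Sigma)(0)\big]+m\big[(g*1_{B^*})(z)-g*1_{B^*}\big].$$
By Newton's theorem, the first bracket is nonnegative, vanishes on $\Sigma$, and is at least $c|x|^2$ for $|x|\ge2R_N$. The second bracket increases with $|x-z|$ and equals $|x-z|^2/(2d)$ on $B^*$. Hence
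$$\Psi(z)=0,\qquad\Psi(x)\ge cm|x-z|^2\quad\text{for all }x.$$

**Step 2: the maximum principle.** Let $w=\tilde h-\Psi$. We have $\Delta\Psi=1_{\Sigma^c}+m1_{B^*}\le\Delta\tilde W$, so
$$-X*\kappa_\eta\le\Delta w\le A\eta^{-d}.$$
Outside a compact set, $w$ equals a constant plus $g*(X*\kappa_\eta-1_\Sigma+m1_{B^*})$. The measure in parentheses has compact support and positive total mass. Thus, at infinity, $w\to-\infty$ if $d=2$, and $w$ approaches its limit strictly from above if $d\ge3$.

The set of maximum points of $w$ is therefore compact and nonempty. It meets $\bigcup_i\overline B(x_i,\eta)$, since otherwise the strong maximum principle would make it open. Choose a maximum point $x^*$ and an index $i$ with $|x^*-x_i|\le\eta$.

Put $n_i=X(B(x_i,5\eta))\ge1$. The function $v=w(x^*)-w$ is nonnegative and vanishes at $x^*$. On $B(x^*,2\eta)$ it satisfies $|\Delta v|\le C\eta^{-d}n_i$. It therefore differs by at most $C\eta^{2-d}n_i$ from the nonnegative harmonic function with the same boundary values. Harnack's inequality gives $v(x_i)\le C\eta^{2-d}n_i$. Since $\tilde h(z)=w(z)\le w(x^*)$,
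$$\tilde h(z)\le\tilde h(x_i)-cm|x_i-z|^2+C\eta^{2-d}n_i.\tag{4}$$

Because $\Delta h_i\le A\eta^{-d}$, the mean value inequality gives
$$\tilde h(x_i)\le h_i(x_i)+C\eta^{2-d}+\tilde g(0).$$
Also $h(y)=h_i(y)+g(y-x_i)$, and, with $c$ as in (4),
$$\tilde g(0)-g(y-x_i)\le CK(L)+\log(1+|x_i-z|)\le CK'+\tfrac c2m|x_i-z|^2 .$$
Insert these bounds in (4), exponentiate, and sum over the possible indices. With $p(x)=e^{-c'm|x-z|^2}$, we get
$$e^{\frac\beta2(\tilde h(z)-h(y))}\le e^{CK'}\sum_ip(x_i)\,e^{\frac\beta2(h_i(x_i)-h_i(y))}\,e^{C\eta^{2-d}n_i}.\tag{5}$$

**Step 3: moving one particle.** Moving $x_i$ to $y$ changes $H$ by $h_i(y)-h_i(x_i)$. This gives the exact identity
$$\mathbb E^W\sum_ip(x_i)e^{\beta(h_i(x_i)-h_i(y))}=\rho(y)\int p,$$
and $\int p\le Cm^{-d/2}$. Next, tile space by cubes of side $\eta$ and apply (1) around each cube. This gives
$$\mathbb E^W\sum_ip(x_i)e^{2C\eta^{2-d}n_i}\le e^{C'\eta^{2-d}}\sum_{\text{cubes}}\sup_{\text{cube}}p\le C'e^{C'\eta^{2-d}}\eta^{-d}m^{-d/2}.$$
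Cauchy–Schwarz in (5) now proves (2).

Finally, average (2) over $y$ with weight $\kappa_\eta(z'-y)$. By (1), $\tilde\rho(z')\le C\eta^{-d}$. Jensen's inequality then gives $\mathbb E^We^{\frac\beta2(\tilde h(z)-\tilde h(z'))}\le e^{CK'}$. Exchanging $z$ and $z'$ proves (3). ∎

## 3. The cost of moving charge

Write $\mathrm{Fl}(f)=X(f)-\int f$. Let $f$ be a Lipschitz function whose support lies in $\Sigma'$, at distance more than $1$ from $\partial\Sigma'$. We say that $f$ has *type $(Q,L)$* if
$$\Delta f=\int(\delta_x-\delta_y)\,\pi(dx,dy),$$
where $\pi\ge0$ has mass at most $Q$ and is carried by pairs $x,y\in\operatorname{supp}f$ with $|x-y|\le L$.

If $\Delta f$ is a measure of total variation at most $Q$, one may take $L=\operatorname{diam}\operatorname{supp}f$. If in addition $f$ is radial, one may pair points along rays, and take for $L$ the width of a shell carrying $\Delta f$.

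**Proposition 6.** Let $\phi$ have type $(Q,L)$. Suppose that $\nu=1+\Delta\phi$ is a nonnegative measure with $\nu(B(x,\eta))\le A$ for all $x$. Put $W_t=V+t\tilde\phi$ and $\mathbb P_t=\mathbb P^{W_t}$. Then, for $0\le t\le1$,
$$\Big|\log\mathbb Ee^{-\beta t\,\mathrm{Fl}(\tilde\phi)}-\frac{\beta t^2}2\int|\nabla\tilde\phi|^2\Big|\le CQK(L).\tag{6}$$
For $0\le t<1$ and any $f$ of type $(Q_f,L_f)$,
$$\mathbb E_t\Big|X(\tilde f)-\int\tilde f\,\Delta W_t\Big|\le CQ_f\Big(K(L_f)+\log\frac1{1-t}\Big),\tag{7}$$
and the relative entropy satisfies
$$\mathrm{Ent}(\mathbb P_t|\mathbb P)\le\frac\beta2\int|\nabla\phi|^2+CQ\Big(K(L)+\log\frac1{1-t}\Big).\tag{8}$$

*Proof.* We have $1-t\le\Delta W_t=1-t+t\,\nu*\kappa_\eta\le C\eta^{-d}$, so Lemma 5 applies with $m=1-t$. Since $\Delta h=\Delta W_t-X$,
$$X(\tilde f)-\int\tilde f\,\Delta W_t=-\int\tilde h\,d(\Delta f)=\int\big(\tilde h(y)-\tilde h(x)\big)\,\pi(dx,dy).$$
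Thus (7) follows from (3) and Jensen's inequality. Taking $f=\phi$ gives
$$\frac d{dt}\log\mathbb Ee^{-\beta t\,\mathrm{Fl}(\tilde\phi)}=-\beta\,\mathbb E_t\mathrm{Fl}(\tilde\phi)=\beta t\int|\nabla\tilde\phi|^2+O\Big(QK(L)+Q\log\frac1{1-t}\Big).$$
The logarithm is integrable on $[0,1]$, which proves (6). Finally,
$$\mathrm{Ent}(\mathbb P_t|\mathbb P)=-\beta t\,\mathbb E_t\mathrm{Fl}(\tilde\phi)-\log\mathbb Ee^{-\beta t\,\mathrm{Fl}(\tilde\phi)}.$$
Together with $\int|\nabla\tilde\phi|^2\le\int|\nabla\phi|^2$, this gives (8). ∎

For lower bounds we use the standard inequality
$$\mathbb P'(\mathcal A)\log\frac1{\mathbb P(\mathcal A)}\le\mathrm{Ent}(\mathbb P'|\mathbb P)+\log2.\tag{9}$$

## 4. Proof of Theorem 2

Let $U$ be smooth, $\Omega=x_0+RU$ and $\eta=R^{-1/(d-1)}$. Let $\Omega_s$ be the set where the signed distance to $\partial\Omega$, negative inside $\Omega$, is less than $s$. Let $\tau_s$ be its torsion function, extended by zero.

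For $|s|\le2\eta$, the sets $R^{-1}(\Omega_s-x_0)$ are uniformly smooth. Hence $|\nabla\tau_s|\le CR$, and the maximum principle gives $|\tau_s-\tau_0|\le CR\eta$. Moreover,
$$\Delta\tau_s=\sigma_s-1_{\Omega_s},$$
where $\sigma_s=|\nabla\tau_s|\,dS$ is the balayage of $1_{\Omega_s}$ onto $\partial\Omega_s$. It satisfies $\sigma_s(B(x,\eta))\le CR\eta^{d-1}=C$. So Proposition 6 applies to $\tau_s$, which has type $(CR^d,CR)$.

We have $K(CR)\le C\Lambda_R$ and $R\eta\le C\Lambda_R$. Also
$$\int|\nabla\tau_s|^2-\int|\nabla\tilde\tau_s|^2=\int(\tau_s*\kappa_\eta*\kappa_\eta-\tau_s)\,d(\Delta\tau_s)=O(R^{d+1}\eta).$$
Since $\int\tilde\tau_s=\int|\nabla\tau_s|^2=T(U)R^{d+2}+O(R^{d+1}\eta)$, formula (6) gives
$$\log\mathbb Ee^{-\beta X(\tilde\tau_s)}=-\frac\beta2T(U)R^{d+2}+O(R^d\Lambda_R).\tag{10}$$

**Upper bound.** The function $\tilde\tau_{-\eta}$ vanishes outside $\Omega$. Hence $\mathbb P(X(\Omega)=0)\le\mathbb Ee^{-\beta X(\tilde\tau_{-\eta})}$, and (10) applies.

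**Lower bound.** We sweep the particles out of $\Omega$ one at a time. The function $V+\tilde\tau_{2\eta}$ is harmonic in $\Omega_\eta$. So, for fixed positions of the other particles,
$$F(x)=\exp\Big(-\beta\Big[V(x)+\tilde\tau_{2\eta}(x)+\sum_{j\ne i}g(x-x_j)\Big]\Big)$$
is continuous and subharmonic in $\Omega_\eta$. The maximum principle and the mean value inequality give
$$\int_\Omega F\le|\Omega|\max_{\partial\Omega_{\eta/2}}F\le M\int_{\Omega_\eta\setminus\Omega}F,\qquad M=\frac{|\Omega|}{|B_{\eta/2}|}\le R^C.$$
Thus $\int F\le\int_{\Omega^c}(1+M1_{\Omega_\eta})F$. Apply this to each variable in turn, and then use $\tilde\tau_{2\eta}\ge0$:
$$\mathbb Ee^{-\beta X(\tilde\tau_{2\eta})}\le\mathbb E\Big[1_{\{X(\Omega)=0\}}(1+M)^{X(\Omega_\eta)}\Big].$$
Let $n_0=C_1R^d$. By Lemma 4(a), the right side is at most
$$(1+M)^{n_0}\,\mathbb P(X(\Omega)=0)+\sum_{n>n_0}(1+M)^ne^{-cn^2R^{2-d}}.$$
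The sum is at most $Ce^{-cC_1^2R^{d+2}/2}$. By (10), this is less than half of $\mathbb Ee^{-\beta X(\tilde\tau_{2\eta})}$ if $C_1$ is large. Since $n_0\log(1+M)=O(R^d\log R)$, the lower bound follows.

A Lipschitz set can be approximated from inside and from outside by smooth sets whose torsional rigidities converge to $T(U)$. Monotonicity of hole probabilities, with a slightly larger $\theta$, gives the last assertion. ∎

## 5. Proof of Theorem 1

### The double layer

Put $q=Q/R^{d-1}$, $\ell=|R-r|$ and $\varsigma=\operatorname{sign}(n-|B_R|)$. Then $c\lambda\le\ell\le Cq$.

Let $\phi=\phi_{R,n}$ be the continuous compactly supported function of $s=|x-x_0|$ with
$$\phi'(s)=\frac{n-|B_s|}{|\partial B_s|}\quad\text{for $s$ between $r$ and $R$},\qquad\phi'(s)=0\quad\text{otherwise}.$$
The measure $\nu=1+\Delta\phi$ is Lebesgue measure with the shell between the radii $r$ and $R$ emptied, and with the mass $Q$ of that shell spread uniformly on $\partial B_R$. Hence $\phi$ has type $(Q,\ell)$, and
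$$\int|\nabla\phi|^2=2I,\qquad\int\phi\,d\nu=n\phi(x_0),\tag{11}$$
where $I=I(R,n)$.

Let $a=|\phi(x_0)|$. We claim that
$$I\ge cQq\lambda,\qquad I\ge cQa.\tag{12}$$
The first bound comes from the part of the integral with $|s-R|\le c\lambda$. If $r<R$, then $|\phi'|\le Cq$ and $\ell\le C\lambda$, so $a\le Cq\lambda$ and the second bound follows. If $r>R$, substitute $u=n-|B_s|$ to get
$$a=\int_0^Q\frac{u\,du}{|\partial B_s|^2},\qquad 2I=\int_0^Q\frac{u^2\,du}{|\partial B_s|^2}.$$
The first integrand increases with $u$, so $I\ge Qa/8$.

Differentiation gives $|\partial_RI|=Q^2/(2|\partial B_R|)$ and $|\partial_nI|=a$. By (12), $|\partial_R\log I|\le C/\lambda$ and $|\partial_n\log I|\le C/Q$. Consequently, for small $\varepsilon$,
$$I(R',n')=(1+O(\varepsilon))I\quad\text{if }|R'-R|\le3\varepsilon\lambda,\ \ |n'-n|\le3\varepsilon Q,\ \ n'\ge0.\tag{13}$$
Here we used that $Q$ and $\lambda$ change by factors $1+O(\varepsilon)$ in this range.

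Choose $\eta=q^{-1/(d-1)}\le1$. Proposition 6 applies to every $\phi_{R',n'}$ in the range (13), because its surface charge has density $O(q)$. Since $K(Cq)\le Cq$, the error terms satisfy
$$QK(Cq)\le CI/\lambda.\tag{14}$$

### Upper bound

Take $\phi=\phi_{R+\varsigma\eta,\,n}$ and $I'=I(R+\varsigma\eta,n)=(1+O(1/\lambda))I$.

If $\varsigma=-1$, then $0\le\phi\le\phi(x_0)$ and $\phi$ vanishes outside $B_{R-\eta}$. If $\varsigma=1$, then $\phi\le0$ and $\phi=\phi(x_0)$ on $B_{R+\eta}$. In both cases $\tilde\phi\le\phi(x_0)1_{B_R}$, and so $X(\tilde\phi)\le n\phi(x_0)$ on $\mathcal A$. By (11), on $\mathcal A$ we have
$$\mathrm{Fl}(\tilde\phi)\le\int\phi\,d(\Delta\phi)=-2I'.$$
Markov's inequality, (6) and (14) give
$$\mathbb P(\mathcal A)\le e^{-2\beta I'}\,\mathbb Ee^{-\beta\,\mathrm{Fl}(\tilde\phi)}\le e^{-\beta I(1-C/\lambda)}.$$

### Lower bound

Fix a small $\varepsilon>0$. If $\varsigma=-1$ and $n\le3\varepsilon Q$, use $\mathcal A\supset\{X(B_R)=0\}$. Since $I(R,0)=\frac12T(B_R)$, Theorem 2 and (13) give
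$$-\log\mathbb P(\mathcal A)\le(1+O(\varepsilon)+o(1))\beta I.\tag{15}$$

In all other cases set
$$\delta=\varepsilon\lambda,\qquad R'=R-3\varsigma\delta,\qquad n'=n+3\varsigma\varepsilon Q,\qquad t=1-\varepsilon,$$
and let $\mathbb P_t$ be the measure associated with $\phi_{R',n'}$. We may assume $\delta>2$.

Let $f$ be a smooth radial cutoff that passes from $1$ on the inside to $0$ on the outside across the shell between the radii $R-\varsigma\delta$ and $R-2\varsigma\delta$. Choose it with $0\le f\le1$ and $|\Delta f|\le C\delta^{-2}$. Then $f$ has type $(CR^{d-1}/\delta,\delta)$, and
$$\varsigma X(B_R)\ge\varsigma X(\tilde f).$$
The transition region of $f*\kappa_\eta*\kappa_\eta$ lies strictly between the radii $R$ and $R'$. It therefore lies in the empty shell of $1+\Delta\phi_{R',n'}$, and
$$\int\tilde f\,\Delta W_t=(1-\varepsilon)n'+\varepsilon\int f.$$
Since $|\int f-n|\le Q+CR^{d-1}\delta\le2Q$,
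$$\varsigma\Big(\int\tilde f\,\Delta W_t-n\Big)\ge3\varepsilon(1-\varepsilon)Q-2\varepsilon Q\ge\frac{\varepsilon Q}2.$$
On the other hand, (7) gives
$$\mathbb E_t\Big|X(\tilde f)-\int\tilde f\,\Delta W_t\Big|\le C_\varepsilon\frac{R^{d-1}q}\lambda=C_\varepsilon\frac Q\lambda.$$
By Markov's inequality, $\mathbb P_t(\mathcal A)\to1$ as $\lambda\to\infty$. Now (8), (9), (13) and (14) give (15) again. Let $\varepsilon\to0$. ∎

## 6. Proof of Theorem 3(a)

Let $c_0$ be a small constant. If $Q\ge c_0R^{d-1}$, apply Theorem 1 to a deficit $A'R^{d-1}$, where $A'\ge A$ is a large constant. This gives the lower bound $e^{-CR^{d-1}}$, which suffices. So assume $Q<c_0R^{d-1}$. We use Lemma 5 with $W=V$ and $\eta=m=1$.

**The density is bounded below.** The function $g-\tilde g$ is integrable and $\rho\le C$, so $\mathbb E[h(z)-\tilde h(z)]\le C$. Take $y=z$ in (2) and apply Jensen's inequality. This gives
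$$\rho\ge c\quad\text{on }\Sigma'.$$
Put $\varepsilon=C_1Q/R^{d-1}$ and $Y=X(B_{R+\varepsilon}\setminus B_{R-\varepsilon})$. Choose $C_1$ so that $\mathbb EY\ge4Q$, and then choose $c_0$ so that $\varepsilon$ is small. Since $\rho_2\le C$, we have $\mathbb EY^2\le C(\mathbb EY)^2$. The Paley–Zygmund inequality gives $\mathbb P(Y\ge2Q)\ge c$.

**A deformation of Mermin–Wagner type.** Let $S_a=\{x:\big||x-x_0|-R\big|<a\}$. Choose a smooth radial vector field $\xi$, supported in $S_1$, with $\|\xi\|_{C^1}\le C$, that equals the outward unit vector on $S_{1/2}$. For $|s|\le\varepsilon$, the map $\Phi_s=\mathrm{id}+s\xi$ is uniformly bi-Lipschitz, preserves $S_1$, and maps $B_{R-s}$ onto $B_R$.

Let $\mathbb Q_s$ be the law of $(\Phi_sx_i)_i$ under $\mathbb P$. When $Y\ge2Q$, one of the two counts $X(B_{R\pm\varepsilon})$ differs from $|B_R|$ by at least $Q$. Hence $\mathbb Q_s(|D_R|\ge Q)\ge c/2$ for $s=\varepsilon$ or for $s=-\varepsilon$. By (9), it remains to prove that
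$$\mathrm{Ent}(\mathbb Q_\varepsilon|\mathbb P)+\mathrm{Ent}(\mathbb Q_{-\varepsilon}|\mathbb P)\le C\varepsilon^2R^{d-1}.$$

A change of variables gives
$$\mathrm{Ent}(\mathbb Q_s|\mathbb P)=\mathbb E\Big[\beta H(\Phi_s\mathbf x)-\beta H(\mathbf x)-\sum_i\log\det D\Phi_s(x_i)\Big].$$
The terms linear in $s$ cancel in the sum of the two entropies. The second derivative of the Jacobian term is $O(X(S_1))$, and $\mathbb EX(S_1)\le CR^{d-1}$. So it suffices to show that
$$\mathbb E\big|\partial_s^2H(\Phi_s\mathbf x)\big|\le CR^{d-1}\qquad(|s|\le\varepsilon).\tag{16}$$

A pair of particles in $S_5$ contributes at most $C\min(|x_i-x_j|^{2-d},|x_i-x_j|^{-d})$. Since $\rho_2\le C$ and $|S_5\cap B(x,a)|\le Ca^{d-1}$, these pairs contribute $O(R^{d-1})$ in expectation.

The remaining terms that depend on $s$ are $\sum_{x_i\in S_1}h^{\rm out}(\Phi_sx_i)$, where
$$h^{\rm out}=h-\sum_{x_j\in S_5}g(\cdot-x_j).$$
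The function $h^{\rm out}-V$ is harmonic in $S_5$. Hence $\nabla^2h^{\rm out}=\nabla^2(h^{\rm out}*\kappa_1*\kappa_1)$ on $S_1$. For $y\in S_1$, this gives
$$\sup_{S_1\cap B(y,2)}|\nabla^2h^{\rm out}|\le C\int_{B(y,3)}|\tilde h(z)-\tilde h(y)|\,dz+C\sum_{x_j\in S_5}(1+|x_j-y|)^{-d}.$$
Both terms have bounded second moments, by (3) and Lemma 4(b). So does $X(B(y,1))$. Cover $S_1$ by $O(R^{d-1})$ balls $B(y,1)$ with $y\in S_1$, and apply Cauchy–Schwarz in each. This proves (16). ∎

## 7. Proof of Theorem 3(b)

Now $d=2$, $0<\Gamma\le2$ and $x_0=0$. We write the particles as $z_1,\dots,z_N\in\mathbb C$, and put $b=\beta/4$. We need concentration for rough statistics, concentration for smooth statistics, and a bound on the mean.

**Lemma 7.** For bounded real $f$, we have $\log\mathbb Ee^{X(f)}\le\int(e^f-1)\rho$.

*Proof.* We use Oppenheim's trickle-down argument [Op], as in [ALOV]. Consider all laws with density proportional to
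$$\prod_{j<k}|z_j-z_k|^\Gamma\prod_j\omega(z_j),$$
where $\omega>0$ almost everywhere and $\omega$ has finite moments of all orders. We show by induction on $N\ge2$ that $\operatorname{Cov}(f(z_1),f(z_2))\le0$ for every such law.

For $N=2$, let $\mathcal B(f,k)=\iint|z-w|^\Gamma f(z)k(w)\omega(z)\omega(w)$. By Schoenberg's theorem, $|z-w|^\Gamma$ is conditionally negative definite for $0<\Gamma\le2$. That is, $\mathcal B(k,k)\le0$ whenever $\int k\omega=0$. Suppose $f$ is centred, so $\mathcal B(f,1)=0$. Choose a constant $a$ with $\int(f-a)\omega=0$. Then $\mathcal B(f,f)\le\mathcal B(f-a,f-a)\le0$.

For $N\ge3$, let $\mathcal Mf(z)=\mathbb E[f(z_2)\mid z_1=z]$. This is a self-adjoint contraction on $L^2$ of the one-particle marginal. Conditioning on $z_3$ gives a law of the same form with $N-1$ particles. By induction,
$$\langle f,\mathcal Mf\rangle=\mathbb E[f(z_1)f(z_2)]\le\mathbb E[(\mathcal Mf(z_3))^2]=\langle f,\mathcal M^2f\rangle.$$
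So the spectrum of $\mathcal M$ lies in $[-1,0]\cup\{1\}$. If $\mathcal Mf=f$, then $f(z_1)=f(z_2)$ almost surely, and $f$ is constant. Hence $\mathcal M\le0$ on centred functions, which completes the induction.

It follows that $\operatorname{Var}X(k)\le\mathbb EX(k^2)$ for every such law and every bounded real $k$. Put $u=e^f-1$ and $G(s)=\log\mathbb E\prod_j(1+su(z_j))$ for $0\le s\le1$. Under the law reweighted by this product,
$$G''(s)=\operatorname{Var}X(k_s)-\mathbb EX(k_s^2)\le0,\qquad k_s=\frac u{1+su}.$$
Therefore $G(1)\le G'(0)=\int u\rho$. ∎

Let $\mathcal O=\{\mathbf z\in\mathbb C^N:\prod_{j<k}(z_j-z_k)\ne0\}$. In $L^2(\mathbb P^W)$, with $\langle F,G\rangle=\mathbb E^W[F\overline G]$, let $\Pi$ be the orthogonal projection onto the symmetric functions that are holomorphic in $\mathcal O$. Related complex-analytic estimates appear in [Be] and, for $\Gamma=2$, in [Cf].

**Lemma 8.** Let $W$ be radial with $\Delta W\ge m>0$. Let $f\in C_c^\infty(\mathbb C)$ and $F=X(f)$. Then
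$$\|F-\Pi F\|^2\le\frac1{bm}\int|\bar\partial f|^2\rho.\tag{17}$$
Every function in the range of $\Pi$ is entire. If $f(e^{it}z)=e^{ikt}f(z)$ for all $t$, then $\Pi F$ is zero for $k=-1$, is constant for $k=0$, and is a multiple of $Z=\sum_jz_j$ for $k=1$.

*Proof.* The domain $\mathcal O$ is pseudoconvex. On it, the complex Hessian of $\beta H$ is $\operatorname{diag}(b\Delta W(z_j))\ge bm$. Under these conditions, Hörmander's theorem [Hö, §2.2] gives a solution of $\bar\partial v=\bar\partial F$ in $\mathcal O$ with
$$\|v\|^2\le(bm)^{-1}\,\mathbb E^W\sum_j|\bar\partial_jF|^2.$$
Symmetrizing $v$ does not increase its norm, and then $F-v$ lies in the range of $\Pi$. This proves (17).

Let $G$ lie in the range of $\Pi$. Near a point where only $z_1$ and $z_2$ coincide, the Laurent series of $G$ in $w=z_1-z_2$ has only even powers. The weight is comparable to $|w|^\Gamma$, and $\int_{|w|<1}|w|^{\Gamma-4}=\infty$ because $\Gamma\le2$. So there are no negative powers. Thus $G$ extends outside an analytic set of codimension two, and hence to all of $\mathbb C^N$.

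Finally, $\Pi$ commutes with rotations. So $\Pi F$ is a symmetric entire function that is homogeneous of degree $k$. ∎

**Lemma 9.** Let $W=V$ and $R\le c\sqrt N$. If $u\in C_c^\infty(B_{3R})$ is real and radial, and $\int u=0$, then
$$\Big|\int u\rho\Big|\le C\min(\|u\|_2,\|\nabla u\|_2).$$

*Proof.* **Step 1: the defect in (17).** By (17) with $m=1$, the Hermitian form
$$\mathcal D(f,k)=\frac1b\int\bar\partial f\,\overline{\bar\partial k}\,\rho-\big\langle(1-\Pi)X(f),(1-\Pi)X(k)\big\rangle$$
is nonnegative on $C_c^\infty(\mathbb C)$. We claim that
$$\mathcal D(f,f)\le b^{-2}\int|\bar\partial^2f|^2\rho.\tag{18}$$

For $\psi\in C_c^\infty(\mathbb C)$, put $\delta_j\psi=\beta\psi(z_j)\partial_jH-\partial\psi(z_j)$. This lies in $L^2(\mathbb P)$ because $\Gamma>0$. Take $\psi=\bar\partial f/b$ and
$$S=\sum_j\delta_j\psi=\sum_j\big(b\bar z_j\psi(z_j)-\partial\psi(z_j)\big)-\frac\Gamma2\sum_{j<k}\frac{\psi(z_j)-\psi(z_k)}{z_j-z_k}.$$
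The function $S$ is bounded, and its derivatives are $O(1+\sum_{j<k}|z_j-z_k|^{-1})$. Integration by parts in $z_j$ gives
$$\langle G,\delta_j\psi\rangle=\langle\bar\partial_jG,\psi(z_j)\rangle.$$
This is valid for each $G$ used below. All of them are locally bounded, so the boundary terms around the other particles vanish.

Put $F=X(f)$ and $J=b^{-1}\int|\bar\partial f|^2\rho$. Then $\langle\Pi F,S\rangle=0$ and $\langle F,S\rangle=J$. On $\mathcal O$ we have $\bar\partial_jS=b\psi(z_j)+\delta_j(\bar\partial\psi)$. Two integrations by parts therefore give
$$\|S\|^2=b\int|\psi|^2\rho+\int|\bar\partial\psi|^2\rho=J+b^{-2}\int|\bar\partial^2f|^2\rho.$$
Expanding $\|F-\Pi F-S\|^2\ge0$ proves (18).

Trivially $\mathcal D(f,f)\le J$ as well. Using $\rho\le C$ and Plancherel's theorem, we obtain
$$\mathcal D(f,f)+\mathcal D(\bar f,\bar f)\le C\min\big(\|\partial f\|_2^2,\|\nabla\partial f\|_2^2\big).\tag{19}$$

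**Step 2: one covariance, computed in two ways.** Put
$$f_1(z)=\frac2{\bar z}\int_0^{|z|}u(s)s\,ds,\qquad f_2(z)=z\chi(|z|/R),$$
where $\chi$ is a fixed smooth cutoff, equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. Then $f_1\in C_c^\infty(B_{3R})$ and $\partial f_1=u$. Also $f_2=z$ on $B_{3R}$, and $\|\nabla\partial f_2\|_2\le C$.

Let $F_i=X(f_i)$ and $a_i=\int\partial f_i\,\rho\in\mathbb R$. Since $\sum_j\beta\partial_jH=b\overline Z$, integration by parts gives $\langle F_i,Z\rangle=a_i/b$ and $\|Z\|^2=N/b$. By Lemma 8, $\Pi F_i=a_iZ/N$ and $\Pi\overline{F_i}=0$. The definition of $\mathcal D$ now gives
$$\langle F_1,F_2\rangle=\frac{a_1a_2}{bN}-\mathcal D(f_1,f_2),\qquad
\langle\overline{F_2},\overline{F_1}\rangle=\frac{a_1}b-\mathcal D(\bar f_2,\bar f_1).$$
The two left sides are equal, and $|a_2|\le CR^2\le N/2$. Hence
$$|a_1|\le2b\big(|\mathcal D(f_1,f_2)|+|\mathcal D(\bar f_2,\bar f_1)|\big).$$
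Cauchy–Schwarz for $\mathcal D$ and (19) finish the proof. ∎

**Conclusion.** Take $\eta=1$, and put
$$f=1_{B_R}*\kappa_1,\qquad k=1_{B_R}*\kappa_R,\qquad u_1=1_{B_R}-f,\qquad u_2=f-\tilde k.$$

*The mean.* The functions $u_1$ and $u_2$ are radial, are supported in $B_{3R}$, and have integral zero. They satisfy $\|u_1\|_2+\|\nabla u_2\|_2\le C\sqrt R$. Lemma 9 applies to $u_2$, and to $u_1$ by approximation in $L^2$. The function $k$ has type $(C,4R)$, so (7) with $t=0$ gives $|\mathbb E\,\mathrm{Fl}(\tilde k)|\le C\log R$. Since $1_{B_R}=u_1+u_2+\tilde k$,
$$|\mathbb ED_R|\le C\sqrt R.\tag{20}$$

*Concentration.* For $|s|\le s_0$, with $s_0$ a small constant, the potential $W=V-sf/\beta$ is radial and satisfies $\frac12\le\Delta W\le2$. Lemma 8 and (1) give
$$\frac{d^2}{ds^2}\log\mathbb Ee^{sX(f)}=\operatorname{Var}^WX(f)\le C\,\mathbb E^WX(|\nabla f|^2)\le CR.$$
Hence $\log\mathbb Ee^{s(X(f)-\mathbb EX(f))}\le Cs^2R$. By Lemma 7,
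$$\log\mathbb Ee^{s(X(u_1)-\mathbb EX(u_1))}\le\int(e^{su_1}-1-su_1)\rho\le Cs^2R.$$
Since $1_{B_R}=f+u_1$, Cauchy–Schwarz gives
$$\log\mathbb Ee^{s(D_R-\mathbb ED_R)}\le Cs^2R\qquad(|s|\le s_0/2).$$
Apply Markov's inequality with $s=\pm cQ/R$ and use (20). This gives $\mathbb P(|D_R|\ge Q)\le Ce^{-cQ^2/R}$. ∎
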